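\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ld}{\mathrm{L}}
\newcommand{\Gri}{\mathfrak{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\dens}{\mathfrak{m}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Capa}{\operatorname{cap}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

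\title{Obstructions for bounded measure equivalence\\ with Grigorchuk's groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Volume growth and isoperimetric profiles obstruct integrable couplings between amenable groups. For bounded couplings, that is, for quasi-isometries, we find much finer obstructions among groups of intermediate growth. Every finitely generated group quasi-isometric to the first Grigorchuk group has a quotient commensurable with it. This group is therefore quasi-isometrically rigid among just-infinite groups and among branch groups. We also prove that, within a continuum of Grigorchuk's groups $G_\omega$, quasi-isometric groups are commensurable.
\end{abstract}

{\small\noindent\textbf{Keywords:} Quantitative measure equivalence, quasi-isometric rigidity, intermediate growth, Grigorchuk group.

\smallskip\noindent\textbf{MSC-classification:} Primary 20F65; Secondary 37A20, 20E08, 20F69.}

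\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Measure equivalence makes ergodic theory available for the study of the large-scale geometry of groups.

\begin{definition}
A \textit{measure equivalence coupling} between finitely generated groups $G$ and $H$ is a measure space with commuting free measure-preserving actions of $G$ and $H$, each with a fundamental domain of finite measure. Returning to these domains defines two \textit{cocycles}. We call the coupling \textit{bounded} if both cocycles are essentially bounded on every generator and each domain is covered by finitely many translates of the other.
\end{definition}

\begin{theorem}[Shalom \cite{Sha}]
Finitely generated amenable groups admit a bounded coupling if and only if they are quasi-isometric.
\end{theorem}

Two obstructions to couplings hold for all groups. They are due to Bowen and to Delabie, Koivisto, Le Ma\^itre and Tessera, and Correia and Paucar extended them to locally compact groups. Here is their simplest case.

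\begin{theorem}[\cite{DKLMT,CP}]
If a coupling from $G$ to $H$ has an integrable cocycle, then the volume growths and the isoperimetric profiles satisfy $V_G\preccurlyeq V_H$ and $j_{1,H}\preccurlyeq j_{1,G}$.
\end{theorem}

The sharpness of such bounds is studied in \cite{CP,DLT,CD,Jiao}. The question behind this line of work is how much of an amenable group a good coupling remembers. Results that recover algebraic structure have been obtained for nilpotent groups \cite{Gro}, for several solvable groups \cite{Sha,EFW}, and recently for polycyclic groups \cite{OAI}. All these groups are elementary amenable.

For groups of intermediate growth, the growth function itself has been the main tool. Grigorchuk \cite{Gri84} used it to produce a continuum of quasi-isometry classes, and Erschler and Zheng \cite{EZ} computed the growth exponent of his first group. To our knowledge, no rigidity or classification theorem was available for these groups.

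\begin{definition}[Grigorchuk \cite{Gri84}]
Let $V=\F_2^2$ and let $\omega=(\omega_k)_{k\geq1}$ be a sequence of non-zero linear forms on $V$. The group $G_\omega$ acts on the binary sequences $x=(x_k)_{k\geq 1}$ and is generated by $V$ and an involution $a$. The element $a$ adds $1$ to $x_1$. An element $s\in V$ fixes the zero sequence and otherwise adds $\omega_k(s)$ to $x_{k+1}$, where $x_k$ is the first non-zero coordinate.
\end{definition}

We write $\W$ for the set of sequences with $\omega_k\neq\omega_{k+1}$ for all $k$. The corresponding groups have intermediate growth, and so are amenable \cite{Gri84}. The \textit{first Grigorchuk group} $\Gri$ is obtained when $\omega$ runs periodically through the three non-zero forms. Two groups are \textit{commensurable} if they have isomorphic subgroups of finite index.

\paragraph{Behaviour of quotients.} Our main result makes no assumption on the other group.

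\begin{theoremletter}[see Theorem~\ref{th:quotient}]\label{A}
Every finitely generated group quasi-isometric to $\Gri$ has a quotient commensurable with $\Gri$.
\end{theoremletter}

Proper quotients of just-infinite groups are finite, and proper quotients of branch groups are virtually abelian \cite{Gri00}. Hence Theorem~\ref{A} gives the following.

\begin{corollaryletter}
A finitely generated just-infinite group or branch group is quasi-isometric to $\Gri$ if and only if it is commensurable with $\Gri$.
\end{corollaryletter}

In particular no simple group is quasi-isometric to $\Gri$. This applies to Nekrashevych's simple groups of intermediate growth \cite{Nek}.

\paragraph{Behaviour of the defining sequence.} The geometry of $G_\omega$ also remembers the tail of $\omega$.

\begin{theoremletter}[see Theorem~\ref{th:classification}]\label{C}
Let $\omega,\omega'\in\W$. If $G_\omega$ and $G_{\omega'}$ are quasi-isometric, then there are $\kappa\in\Z$ and $\tau\in\Aut V$ with $\omega'_{k+\kappa}\circ\tau=\omega_k$ for all large $k$. If $\omega$ is not eventually periodic, the following are equivalent:
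\begin{enumerate}[label=(\roman*)]
\item $G_\omega$ and $G_{\omega'}$ are quasi-isometric;
\item $G_\omega$ and $G_{\omega'}$ are commensurable;
\item there is $\tau\in\Aut V$ with $\omega'_k\circ\tau=\omega_k$ for all large $k$.
\end{enumerate}
\end{theoremletter}

For instance, if $\omega\in\W$ is not eventually periodic, then $G_\omega$ is not quasi-isometric to $G_\omega\times G_\omega$. Indeed this product is commensurable with $G_{\omega'}$, where $\omega'$ is $\omega$ with one term added in front.

\begin{remark}
We do not prove that the kernel in Theorem~\ref{A} is finite, so the quasi-isometric rigidity of $\Gri$ among all groups remains open. For the countably many eventually periodic sequences, we do not determine which shifts $\kappa$ occur in Theorem~\ref{C}. Our proofs use bounded couplings and do not cover integrable ones.
\end{remark}

\paragraph{Main ingredients.} The group $G_\omega$ has a Schreier graph with four ends, its graph of germs. This graph is central in the study of growth and random walks \cite{Ers,BE}. We think of a group element as moving infinitely many \textit{particles} on it.
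\begin{itemize}
\item We first prove a splitting result for actions of products of amenable groups. If four ends all carry positive $\ld^1$-capacity, then one of the two factors preserves a finite measure. This plays the role that bounded cohomology plays for non-amenable products in \cite{MS}. The proof uses the uncrossing of isolating cuts \cite{DJPSY}, and was suggested by Tsirelson's theorem on triple points \cite{Tsi}.
\item It follows that a bounded coupling matches the particles of the two groups. As in \cite{DKLMT,CP}, we compare the groups through $\ld^1$-norms of gradients on the coupling. A flux estimate and a parity identity then show that the matching preserves the binary tree at deep levels, with probability tending to one.
\item For an arbitrary group $H$, we compare two independent copies of the coupling, following Furman \cite{Fur} and Bader, Furman and Sauer \cite{BFS}. This makes $H$ act on the particles. A deterministic identity that holds with positive probability is true, so the approximate statements become exact for $H$.
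\end{itemize}
Algebraic counterparts of the matching of particles are R\"over's computation of the commensurator of $\Gri$ \cite{Rov} and Matte Bon's rigidity results for actions on graphs of small growth \cite{MB}. We do not use them.

\paragraph{Outline of the paper.} Section~\ref{sec:prel} fixes notations, and Section~\ref{sec:lemma} contains the splitting result. We match particles in Section~\ref{sec:particles}. Section~\ref{sec:tree} treats the tree and proves Theorem~\ref{C}. Theorem~\ref{A} is proved in Section~\ref{sec:quotient}.

\section{Preliminaries}\label{sec:prel}

\subsection{Conventions and notations}

Generating sets are finite and symmetric, and word metrics are right-invariant. Measure spaces are standard and $\sigma$-finite, and null sets are ignored. Convergence in measure means convergence in measure on every set of finite measure. A sequence of events holds \textit{with high probability} (w.h.p.) if their probabilities tend to $1$. All sequences $\omega$ belong to $\W$, and $\sigma$ is the shift on sequences.

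\subsection{Grigorchuk's groups}

Let $\partial T$ be the space of binary sequences, $X$ the set of finitely supported ones, and $o$ the zero sequence. Let $\ell(x,y)$ be the first index at which $x$ and $y$ differ. The \textit{cylinder} and the \textit{sphere} of level $k$ around $x$ are
$$C_k(x)=\{y\mid \ell(x,y)>k\},\qquad S_k(x)=\{y\mid\ell(x,y)=k\}.$$
We use the same notations for their traces on $X$.

The group $G=G_\omega$ preserves $\ell$. On a cylinder of level $k$, an element of $G$ acts on the coordinates beyond $k$ by an element of $G_{\sigma^k\omega}$, called its \textit{section}. For $k\geq1$, the section of $s\in V$ is $s$ at $C_k(o)$ and $a^{\omega_k(s)}$ at $S_k(o)$. All other sections of generators are trivial.

Hence the sections of $g$ along $x$ are eventually trivial if $x\notin X$. If $x\in X$, they are eventually equal to some $c(g,x)\in V$. We write $V$ additively. The map $c$ is a cocycle, and on generators its only non-zero values are $c(s,o)=s$.

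The \textit{graph of germs} at $x$ is the Schreier graph of $G$ modulo the subgroup of elements acting trivially near $x$. If $x\notin X$, every vertex has at most two neighbours besides itself. If $x\in X$, the graph is $X\times V$, with the action $g(x,v)=(gx,v+c(g,x))$. It consists of four rays $X\times\{v\}$, the \textit{legs}, with adjacent origins.

The \textit{depth} $|x|$ of $x\in X$ is its distance to $o$ in the Schreier graph $X$. Note that $c(g,x)=0$ if $|x|>|g|$. Let $P$ be the stabilizer of $o$ and $s_k$ the non-zero element of $\ker\omega_k$. The subgroup
$$G_k^+=\Big\{g\in G_{\sigma^k\omega}\ \Big|\ \omega_k\Big(\sum_{x}c(g,x)\Big)=0\Big\}$$
has index two. It is generated by $a$, $s_k$ and $s_{k+1}as_{k+1}$, and it does not contain $s_{k+1}$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=(\roman*)]
\item Depth is a bijection $X\to\N$. We have $|x|<2^k$ if and only if $x_i=0$ for all $i>k$. We have $y\in C_k(x)$ if and only if $|y|+\frac12\equiv\pm(|x|+\frac12)$ modulo $2^{k+1}$.
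\item For $g\in G$, $x\in X$ and $k\geq1$,
\begin{equation}\label{eq:parity}
(gx)_{k+1}-x_{k+1}=\omega_k\Big(\sum_{y\in S_k(x)}c(g,y)\Big).
\end{equation}
\item For a cylinder $U$ of level $k$, the group $R_U$ of elements supported in $U$ has finite index in $G_{\sigma^k\omega}$. The product of these $2^k$ groups has finite index in $G$.
\item Each of the three generators of $G_k^+$ is the section at $S_k(o)$ of an element of $P$ of length at most $7\cdot2^k$. The group $G_k^+$ is transitive on $X$ and on the ordered pairs with $\ell=1$. Consequently $G$ is transitive on the ordered pairs of points of $X$ with a given value of $\ell$.
\item Let $\varphi\colon X\to V^*$ satisfy $\sum_y\varphi(y)(c(g,y))=0$ for all $g\in G_k^+$. Then $\varphi$ is constant, equal to $0$ or to $\omega_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The generators connect $X$ in the order of the reflected Gray code, and these are the standard properties of that code.

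(ii) Both sides are cocycles, and they agree on generators.

(iii) The element $s_1$ is supported in $C_1(o)$. So $G$ contains $Q\times Q$, where $Q$ is the normal closure of $s_1$ in $G_{\sigma\omega}$. The quotient $G_{\sigma\omega}/Q$ is generated by $a$ and $s_2$, and $(as_2)^4=1$ in $G_{\sigma\omega}$. Thus $Q$ has finite index, and we conclude by induction.

(iv) In $G_{\sigma^{k-1}\omega}$, the elements $s_{k+1}$, $as_ka$ and $(as_{k+1}a)s_{k+1}(as_{k+1}a)$ fix $o$. Their sections at $S_1(o)$ are the three generators. Moreover each generator of $G_{\sigma^{k-1}\omega}$ is the section at $C_{k-1}(o)$ of an element of length at most $2^k$ preserving this cylinder. For elements of $V$ this is clear. For $a$, conjugate a suitable element of $V$ by a geodesic word from $o$ to depth $2^{k-1}-1$. This proves the first assertion.

In $G_{\sigma^k\omega}$, the element $s_{k+1}\notin G_k^+$ fixes both $o$ and $ao$. So $G_k^+$ is transitive on $X$, and $P$ is transitive on every $S_k(o)$. Applying this to $G_{\sigma^k\omega}$ and using $s_{k+1}$ again gives the transitivity of $G_k^+$ on pairs.

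(v) Put $F(g)=\sum_y\varphi(y)(c(g,y))$. Then $F(ag)=F(g)$, and $F(sg)=F(g)+\varphi(g^{-1}o)(s)$ for $s\in V$. Taking $g\in G_k^+$ and $s=s_k$ shows that every $\varphi(y)$ vanishes on $s_k$. If $g\notin G_k^+$, then $F(s_{k+1}g)=F(s_{k+1}ag)=0$, so
$$\varphi(g^{-1}o)(s_{k+1})=F(g)=F(ag)=\varphi(g^{-1}ao)(s_{k+1}).$$
By (iv), the pairs $(g^{-1}o,g^{-1}ao)$ are all the pairs with $\ell=1$. Hence $\varphi$ is constant.
\end{proof}

\subsection{Charts and particles}\label{sec:charts}

We use bounded couplings in the following form.

\begin{definition}
A \textit{base} is a free measure-preserving action of a finitely generated group $H$ on a probability space $(Z,\nu)$. A \textit{chart} is a cocycle $\alpha\colon H\times Z\to G_\omega$ such that the maps $h\mapsto\alpha(h,z)$ are quasi-isometries with constants independent of $z$. It is \textit{tautological} if $H=G_\omega$ and $\alpha(g,z)=g$.
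\end{definition}

If $H$ is quasi-isometric to $G_\omega$, then a chart exists \cite{Sha}. Indeed the amenable group $H$ acts by $(hf)(k)=f(kh)f(h)^{-1}$ on a compact space of quasi-isometries with $f(1)=1$. Take an invariant measure, multiply by a Bernoulli shift to get freeness, and set $\alpha(h,f)=f(h)$.

The \textit{bundle of particles} of $\alpha$ is $\PP_\alpha=Z\times X$, with the action $h(z,x)=(hz,\alpha(h,z)x)$. It carries the product $\mu$ of $\nu$ and the counting measure. We call $x$ the \textit{position} of the particle $(z,x)$.

\paragraph{Change of base.} Given $\alpha$, choose a measurable set $Z_0\subset Z$ that is maximal $R$-separated in each orbit, with $R$ so large that $\alpha$ is injective on it in each orbit. Let $Z_\alpha$ be the quotient of $G_\omega\times Z_0$ by $(g,hz)\sim(g\alpha(h,z),z)$. For a fixed large ball $B$, each class meets $B\times Z_0$ in a non-empty finite set. So $Z_\alpha$ has finite measure, and it is a base for $G_\omega$ after normalization.

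The set $Z_0$ is a net in every orbit of both $Z$ and $Z_\alpha$. Using bounded retractions onto $Z_0$, we transport charts from either base to the other, and $\alpha$ becomes tautological. Each base is cut into finitely many pieces that are injected into the other one. On each piece, measures are proportional and positions change by a fixed group element. This preserves all the assertions of Theorem~\ref{th:particles} and Lemma~\ref{lem:flux}, and those of Theorem~\ref{th:tree} but the last. In their proofs we may therefore make any one chart tautological.

\paragraph{Density.} Fix a Banach limit $\mathrm{LIM}$. The \textit{density} of a measurable set $A\subset\PP_\alpha$ is the function $\dens_\alpha(A)\in\ld^\infty(Z)$ defined by
$$\int f\,\dens_\alpha(A)\,d\nu=\mathrm{LIM}_i\int f(z)\,2^{-i}\,\#\{x\mid (z,x)\in A,\ |x|<2^i\}\,d\nu(z)\qquad(f\in\ld^1(Z)).$$
Density is finitely additive and $H$-equivariant, and it commutes with restriction to subsets of $Z$. A cylinder of level $k$ has density $2^{-k}$.

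Suppose that $\alpha$ is tautological and that $p\mapsto A(p)$ assigns equivariantly to each particle a set of particles over the same point of $Z$. By Lemma~\ref{lem:basic}(iv), for any points $y_k\in S_k(o)$,
\begin{equation}\label{eq:spheres}
\int\dens_\alpha(A(z,o))\,d\nu=\sum_{k\geq1}2^{-k}\,\nu\{z\mid y_k\in A(z,o)\}.
\end{equation}
In the same way, if invariant sets $E_k\subset\PP_\alpha$ tend to $\emptyset$ in measure, then
\begin{equation}\label{eq:rare}
2^k\,\dens_\alpha(C_k(p)\cap E_k)\longrightarrow0\quad\text{in measure.}
\end{equation}

\section{A preparatory lemma}\label{sec:lemma}

Let a finitely generated group $A$ act on $(\Omega,\mu)$, preserving the measure. For a bounded function $u$ and an invariant set $E$, put
$$|\nabla u|=\sum_s|u\circ s-u|,\qquad \Per_A(u;E)=\int_E|\nabla u|\,d\mu,\qquad \Capa_A(u;E)=\inf_{f\in\ld^2}\Per_A(u+f;E),$$
where $s$ runs over the generators. We omit $E$ when $E=\Omega$, and we only consider functions $u$ of finite perimeter. The \textit{capacity} is a seminorm in $u$, and a finite measure in $E$.

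We will use three elementary facts.
\begin{itemize}
\item The infimum can be restricted to bounded functions $f$ whose support has finite measure. To see this, replace $f$ by $\operatorname{sign}(f)\min((|f|-\delta)_+,1/\delta)$ and let $\delta\to0$.
\item If $u$ has zero capacity for a subgroup of finite index, then it has zero capacity for $A$. To see this, average over coset representatives.
\item Define the \textit{finite part} of $A$ as the essential union of the invariant sets of finite measure, and the \textit{null part} as its complement. All capacities vanish on the finite part.
\end{itemize}

A partition $(\chi_v)_{v\in V}$ of $\Omega$ into four indicator functions of finite perimeter is \textit{essential} if $\Capa_A(\sum_{v\in S}\chi_v;E)>0$ for every proper non-empty $S\subset V$ and every invariant $E$ of positive measure. Here is the goal of the section.

\begin{lemma}\label{lem:split}
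Let $A$ and $B$ be finitely generated amenable groups. If an action of $A\times B$ has an essential partition, then almost every point lies in the finite part of exactly one of $A$ and $B$.
\end{lemma}

The first step uses the regularization of \cite{ROF} and its contraction property \cite{BC}.

\begin{lemma}\label{lem:rof}
For an action of $A\times B$, if $\Capa_A(u)=\Capa_B(u)=0$, then $\Capa_{A\times B}(u)=0$.
\end{lemma}

\begin{proof}
For $\lambda>0$, let $Ju$ be the unique minimizer of $\Per_A(w)+\lambda\|w-u\|_2^2$ over $w\in u+\ld^2$. It is bounded, and $\Per_A(Ju)\to\Capa_A(u)$ as $\lambda\to0$.

Suppose $u-u'\in\ld^1\cap\ld^2$. Put $\delta=Ju-Ju'$, and let $\phi$ be $\delta$ truncated to $[-t,t]$. For $0\leq\varepsilon\leq1$ we have pointwise
$$|\nabla(Ju-\varepsilon\phi)|+|\nabla(Ju'+\varepsilon\phi)|\leq|\nabla Ju|+|\nabla Ju'|.$$
Minimality then gives $\langle\delta,\phi\rangle\leq\langle u-u',\phi\rangle\leq t\|u-u'\|_1$. Dividing by $t$ and letting $t\to0$, we get $\|Ju-Ju'\|_1\leq\|u-u'\|_1$.

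Since $J$ commutes with $B$, it does not increase $\Per_B$. Choose $\lambda$ so that $\Per_A(Ju)$ is small. Then apply to $Ju$ the analogous operator for $B$. The result lies in $u+\ld^2$, and both its perimeters are small.
\end{proof}

The second step says that averaging leaves room for only two ends.

\begin{lemma}\label{lem:two}
Let $(\chi_v)_{v\in V}$ be a partition of finite $A$-perimeter, and $\mathcal I$ a $\sigma$-algebra of $A$-invariant sets. Let each $T_n$ be a finite average of measure-preserving transformations or a conditional expectation. Assume that $T_n$ commutes with $A$ and with multiplication by $\mathcal I$-measurable functions. Assume also that, whenever $u\colon\Omega\to[0,1]$ equals some $\chi_v$ outside a set of finite measure:
\begin{enumerate}[label=(\alph*)]
\item $\Capa_A((T_nu)^2-\chi_v)=0$ for every $n$;
\item every weak$^*$ limit point of $(T_n^*T_nu)$ is $\mathcal I$-measurable.
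\end{enumerate}
Then no non-zero measure on $\mathcal I$ is dominated by three of the four measures $\Capa_A(\chi_v;\cdot)$.
\end{lemma}

\begin{proof}
Write $\Capa_v=\Capa_A(\chi_v;\cdot)$ and fix $\varepsilon>0$. Choose functions $u_v$ as in the statement with $\sum_v\Per_A(u_v)\leq\sum_v\Capa_v(\Omega)+\varepsilon$.

We may assume that $\sum_vu_v\leq1$. Indeed, replace $u_v$ by $(u_v-\max_{w\neq v}u_w)_+$. This map of $[0,1]^V$ fixes the basis vectors. It is $1$-Lipschitz for the $\ell^1$-norm, because it is continuous and its only non-zero coordinate is the largest entry minus the second largest.

The measure $\Per_A(u_v;\cdot)$ dominates $\Capa_v$, with an excess of mass at most $\varepsilon$. For $E\in\mathcal I$, assumption (a) gives
$$\Capa_v(E)\leq\Per_A((T_nu_v)^2;E)\leq2\int_ET_nu_v\cdot T_n|\nabla u_v|\,d\mu=2\int_ET_n^*T_nu_v\cdot|\nabla u_v|\,d\mu.$$
Along a subsequence, $T_n^*T_nu_v$ converges weak$^*$ to an $\mathcal I$-measurable function $g_v\geq0$, and $\sum_vg_v\leq1$. Thus $\Capa_v(E)\leq2\int_Eg_v\,d\Capa_v+2\varepsilon$. Taking $E=\{g_v<1/2\}$ yields
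$$\int(1-2g_v)_+\,d\Capa_v\leq2\varepsilon.$$
Any three of the functions $1-2g_v$ add up to at least $1$. So a measure dominated by three of the $\Capa_v$ has mass at most $6\varepsilon$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
The projections onto the $A$-invariant and the $B$-invariant vectors of $\ld^2$ commute. On the intersection of the two finite parts, they preserve integrals. So this intersection lies in the finite part of $A\times B$, which is empty because the partition is essential.

Suppose now that the two null parts meet, and restrict the action to their intersection. Let $\mathcal I$ consist of the $(A\times B)$-invariant sets, and let $T_n$ average over two-sided F\o lner sets of $B$. Assumption (a) of Lemma~\ref{lem:two} is clear. Limit points of $T_n^*T_nu$ are $B$-invariant. They are also $A$-invariant, since $T_n(u\circ s-u)\to0$ in $\ld^2$ for $s\in A$, by the mean ergodic theorem.

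We apply Lemma~\ref{lem:two} to $A$, and symmetrically to $B$. We obtain a set $E\in\mathcal I$ of positive measure and subsets $S_A,S_B\subset V$, each with at most two elements, such that $\Capa_A(\chi_v;E)=0$ for $v\notin S_A$ and $\Capa_B(\chi_v;E)=0$ for $v\notin S_B$.

If some $v$ lies outside $S_A\cup S_B$, put $S=\{v\}$. Otherwise $S_A$ and $S_B$ are complementary, and we put $S=S_A$. In both cases $\sum_{v\in S}\chi_v$ has zero capacity on $E$ for $A$ and for $B$, because $\sum_v\chi_v=1$. By Lemma~\ref{lem:rof}, the partition is not essential, a contradiction.
\end{proof}

\section{Behaviour of the particles}\label{sec:particles}

In this section and the next, $\alpha$ and $\alpha'$ are charts over the same base, with values in $G=G_\omega$ and $G'=G_{\omega'}$. We write $\PP,\PP'$ for their bundles, $\dens,\dens'$ for their densities, and $c,c'$ for the cocycles of germs. When $\alpha$ is tautological, $L$ is a constant with $|\alpha'(g,z)|\leq L|g|$.

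\begin{theorem}\label{th:particles}
There is a unique measurable family of bijections $\Phi_z\colon X\to X$ with
$$\Phi_{hz}\circ\alpha(h,z)=\alpha'(h,z)\circ\Phi_z.$$
There is a unique pair made of an invariant map $\tau\colon\PP\to\Aut V$ and a map $e\colon\PP\to V$ such that $\dens(\{e\neq0\})=0$ and, for $p=(z,x)$,
\begin{equation}\label{eq:germs}
c'(\alpha'(h,z),\Phi_zx)=\tau(p)\,c(\alpha(h,z),x)+e(hp)-e(p).
\end{equation}
Moreover there is a constant $\Lambda$ such that, as $|x|\to\infty$,
\begin{equation}\label{eq:depth}
\nu\{z\mid e(z,x)\neq0\}\longrightarrow0,\qquad\nu\{z\mid|\Phi_zx|>\Lambda|x|\}\longrightarrow0.
\end{equation}
\end{theorem}

We will identify $\PP$ with $\PP'$ through $\Phi$. Take $\Lambda$ to be a power of two. Then \eqref{eq:depth} and its symmetric version give $\Lambda^{-1}\dens\leq\dens'\leq\Lambda\dens$. By uniqueness, the data $(\Phi,\tau,e)$ are compatible with exchanging the two charts, and they compose when there are three charts.

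\begin{proof}
Assume that $\alpha$ is tautological. Let $G$ act on $\Omega=\PP'\times V=Z\times X\times V$ through $\alpha'$ and the action of $G'$ on its graph of germs. Let $\chi_v$ be the indicator function of the leg $v$. It has finite perimeter, as $\alpha'$ is bounded. Translations by $V$ commute with $G$ and permute the $\chi_v$.

\textbf{Step 1: the partition is essential for every subgroup $G_0$ of finite index.} The restriction of $\alpha'$ to $G_0$ is a chart. So for $R$ large, the set $\Omega_R$ of points of depth at most $R$ meets every $G_0$-orbit.

Fix $w\in V$. For $\xi=(z,x,v)\in\Omega_R$, let $(\lambda_n)$ be a path from $1$ in $G'$ that moves $(x,v)$ along the geodesic ray going out the leg $w$. We choose it depending only on $(x,v)$. Choose measurably $g_n\in G_0$, with $g_0=1$ and $\alpha'(g_n,z)$ at bounded distance from $\lambda_n$, and put $\xi_n=g_n\xi$. Consecutive points $\xi_n$ are at bounded distance. The point $\xi_n$ has depth $n+O(1)$, and lies in the leg $w$ for large $n$.

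The map $(n,\xi)\mapsto\xi_n$ is boundedly many-to-one. Indeed $\xi_n$ determines $n$, then $\lambda_n$, then $g_n$, up to boundedly many choices. So for every $G_0$-invariant set $E$ and every $u$,
$$\int_{E\cap\Omega_R}\sum_n|u(\xi_{n+1})-u(\xi_n)|\,d\mu(\xi)\leq C\Per_{G_0}(u;E).$$
For the same reason, almost every sequence $(\xi_n)$ eventually leaves any given set of finite measure. Let $u$ equal $\sum_{v\in S}\chi_v$ outside such a set. Using one leg in $S$ and one outside $S$, we get $\mu(E\cap\Omega_R)\leq2C\Per_{G_0}(u;E)$, as required.

\textbf{Step 2: a map to the boundary.} For a cylinder $U$, let $B_U$ be the group of elements fixing $U$ pointwise. By Lemma~\ref{lem:basic}(iii), $R_U\times B_U$ has finite index in $G$. Let $N_U\subset\Omega$ be the null part of $R_U$. By Lemma~\ref{lem:split}, it is the finite part of $B_U$.

Since $R_{U'}\subset B_U$ for $U'$ disjoint from $U$, the sets $N_U$ of a given level are disjoint. They cover $\Omega$, since the finite part of $\prod_UR_U$ is empty and contains the intersection of the finite parts of the factors. We also have $gN_U=N_{gU}$, and $N_{U'}\subset N_U$ when $U'\subset U$. So there is a $G$-equivariant map $\zeta\colon\Omega\to\partial T$ with $\zeta^{-1}(U)=N_U$. It is invariant under the translations by $V$.

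\textbf{Step 3: averaging.} Let $E_n$ be the operator which, on each $N_U$ of level $n$, is the conditional expectation onto the $B_U$-invariant functions. The $E_n$ commute with $G$ and form a decreasing sequence of projections of $\ld^2$. Let $u\colon\Omega\to[0,1]$ equal $\chi_v$ outside a set of finite measure, and let $\phi$ be Lipschitz with $\phi(0)=0$ and $\phi(1)=1$. We claim that
\begin{equation}\label{eq:class}
\Capa_G(\phi(E_nu)-\chi_v)=0.
\end{equation}
On $N_U$, all $B_U$-capacities vanish. Let $T_m$ be F\o lner averages over $B_U$. On $N_U$, the functions $T_mu$ converge to $E_nu$ in measure, and their $R_U$-gradients converge in $\ld^1$. So the $R_U$-gradient of $\phi(T_mu)$ converges in $\ld^1$ to that of $\phi(E_nu)$. As $\phi(T_mu)-\chi_v$ has support of finite measure, the $R_U$-capacity in \eqref{eq:class} vanishes on $N_U$ too. By Lemma~\ref{lem:rof}, the capacity for $\prod_UR_U$ vanishes on each $N_U$. This subgroup has finite index, which proves \eqref{eq:class}.

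Let $\Omega_0$ be the complement of the support of the intersection of the ranges of the $E_n$ in $\ld^2$. It is $G$-invariant, and $E_n\to0$ strongly on $\ld^2(\Omega_0)$. On $\Omega_0$, weak$^*$ limit points of $E_nu$ are therefore $G$-invariant. Lemma~\ref{lem:two}, with $T_n=E_n$, contradicts Step~1 unless $\Omega_0$ is null.

Hence the intersection $\mathcal F$ of the $\sigma$-algebras defining the $E_n$ is $\sigma$-finite. Let $u_v$ be the conditional expectation of $\chi_v$ on $\mathcal F$. By martingale convergence, $E_n\chi_v\to u_v$ almost everywhere and the gradients converge in $\ld^1$. So $\Capa_G(\phi(u_v)-\chi_v)=0$ for every $\phi$ as above.

\textbf{Step 4: the four legs.} The value $u_v(g\xi)$ only depends on the germ of $g$ at $\zeta(\xi)$. So $\xi$ defines four functions on the graph of germs at $\zeta(\xi)$. Fix $t\in[1/2,1)$ and put $\phi(r)=(r-t)_+/(1-t)$. The four sets $\{u_v>t\}$ are disjoint.

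Let $E$ be the invariant set of points for which $\{u_v>t\}$ has only finite components in the graph of germs. Exhaust $\Omega$ by sets of $\mathcal F$ of finite measure, and keep only the components contained in them. This approximates $\phi(u_v)$ on $E$, in perimeter, by functions whose support has finite measure. Thus $\Capa_G(\chi_v;E)=0$, and $E$ is null by Step~1.

So the graph of germs at $\zeta(\xi)$ contains four disjoint infinite connected sets. This forces $\zeta(\xi)\in X$. Letting $t\to1$, we also get a permutation $\beta_\xi$ of $V$ such that, for each $w$,
\begin{equation}\label{eq:limit}
u_{\beta_\xi(w)}(g\xi)\longrightarrow1\quad\text{as }|g\zeta(\xi)|\to\infty\text{ with }c(g,\zeta(\xi))=w.
\end{equation}

\textbf{Step 5: the bijection.} The map $\zeta$ gives an equivariant map $\PP'\to\PP$ over $Z$. By symmetry there is one in the other direction. Now the only equivariant map $\PP\to\PP$ over $Z$ is the identity. Indeed the image of $(z,o)$ has a position whose law is a $P$-invariant probability measure on $X$, and $\{o\}$ is the only finite orbit of $P$. This proves the existence and uniqueness of $\Phi$. For the second part of \eqref{eq:depth}, let $g_x$ be a geodesic word from $o$ to $x$. Then $|\Phi_zx|\leq L|x|+|\Phi_{g_x^{-1}z}o|$.

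\textbf{Step 6: the germs.} Every permutation of $V$ is affine. So for $\xi=(p,v)$ we can write $\beta_\xi(w)=v+\tau(p)w-e(p)$. The relation $\beta_{g\xi}(w)=\beta_\xi(w+c(g,\zeta(\xi)))$ says that $\tau$ is invariant and that \eqref{eq:germs} holds.

The set $F_x=\{\xi\mid\zeta(\xi)=x,\ \beta_\xi(0)=0\}$ belongs to $\mathcal F$ and has measure $1$. Since $c(g_x,o)=0$, it equals $g_xF_o$. By \eqref{eq:limit},
$$\nu\{z\mid e(z,x)=0\}=\int_{F_x}\chi_0\,d\mu=\int_{F_x}u_0\,d\mu=\int_{F_o}u_0\circ g_x\,d\mu\longrightarrow1.$$

Finally let $(\tau_1,e_1)$ be another pair. The function $(p,v)\mapsto(\tau-\tau_1)(p)v+(e-e_1)(p)$ is invariant for the action on $\PP\times V$ defined by $c$. Using $g_x$, we see that $\nu\{z\mid(e-e_1)(z,x)\neq0\}$ does not depend on $x$. So it vanishes. Invariance under $V$ at the position $o$ then gives $\tau=\tau_1$.
\end{proof}

\section{Behaviour of the tree}\label{sec:tree}

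A particle $p$ now has cylinders $C_k(p)$ and $C'_k(p)$ in the two charts, both seen as sets of particles. We put $\ell'_z(x,y)=\ell(\Phi_zx,\Phi_zy)$. This is an invariant function of pairs of particles.

\begin{theorem}\label{th:tree}
There is a unique bounded invariant function $\kappa\colon\PP\to\Z$ such that
$$2^k\,\dens\big(C_k(p)\mathbin\triangle C'_{k+\kappa(p)}(p)\big)\longrightarrow0\quad\text{in measure.}$$
It satisfies $2^k\,\dens(\{q\in C_k(p)\mid\kappa(q)\neq\kappa(p)\})\to0$ in measure. For almost every $p$, we have $\omega'_{k+\kappa(p)}\circ\tau(p)=\omega_k$ for all large $k$. If $\alpha$ is tautological, then $\int2^{-\kappa(z,o)}d\nu=1$.
\end{theorem}

\subsection{Outline of the proof}

Two particles in the same cylinder of level $j$ cannot move independently while one of them stays near the origin. Lemma~\ref{lem:flux} deduces from this that $\ell'-\ell$ is bounded w.h.p.\ at deep levels. Proposition~\ref{prop:window} then uses \eqref{eq:parity} to show that $\ell'-\ell$ is locally constant. A martingale argument shows that its value converges. We assume throughout the proofs that $\alpha$ is tautological.

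\subsection{Proof of the theorems}

\begin{lemma}\label{lem:flux}
There is a constant $C$ such that:
\begin{enumerate}[label=(\roman*)]
\item $2^j\,\dens(C'_j(p)\setminus C_{j-C}(p))\to0$ in measure as $j\to\infty$;
\item $\sup_{\ell(x,y)=k}\nu\{z\mid|\ell'_z(x,y)-k|>C\}\to0$ as $k\to\infty$.
\end{enumerate}
The same holds with the two charts exchanged.
\end{lemma}

\begin{proof}
(i) Choose $C$ with $7L\leq2^{C-2}$. Put $D_j=\{z\mid|\Phi_zo|\geq2^{j-2}\}$, so that $\nu(D_j)\to0$. Put $A_y=\{z\mid\ell'_z(o,y)>j\}$. For $y\in S_k(o)$, the number $p_k=\nu(A_y)$ depends only on $k$ and $j$.

Let $\rho\colon\mathbb R\to\mathbb R$ be $2$-Lipschitz, at bounded distance from the identity, and constant on each interval $\{t\mid|t+\frac12-i2^{j+1}|\leq2^{j-1}\}$ with $i\in\Z$.

Fix $k\leq j-C$. By Lemma~\ref{lem:basic}(iv), there is a sequence of distinct points $y_i=h_iy_0$ of $S_k(o)$, with $h_0=1$, $h_i\in P$ and $|h_{i+1}h_i^{-1}|\leq7\cdot2^k$. For $z\in A_{y_0}$ we have $h_iz\in A_{y_i}$. Consider the numbers $\rho(|\Phi_{h_iz}y_i|)$.

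The step from $i$ to $i+1$ changes this number by at most $14L\,2^k$. It does not change it at all if $h_iz\notin D_j$. Indeed, by Lemma~\ref{lem:basic}(i), $|\Phi_{h_iz}y_i|+\frac12$ is then within $2^{j-2}$ of $2^{j+1}\Z$, and it moves by at most $2^{j-2}$.

Let $N\to\infty$, with $j$ and $k$ fixed. Before its depth first reaches $N$, the sequence $(y_i)$ visits at least a constant times $N$ points of depth at least $N/2$. By \eqref{eq:depth} for the exchanged charts, the expected number of $y$ with $\Lambda|\Phi_zy|<|y|<N$ is $o(N)$. So one of these points satisfies $|\Phi_zy_i|\geq N/2\Lambda$ with probability $1-o(1)$. Summing the steps up to this point and integrating over $A_{y_0}$, we get
$$p_k\,\frac N{2\Lambda}\leq14L\,2^k\sum_{y\in S_k(o),\ |y|<N}\nu(A_y\cap D_j)+o(N).$$
Thus $2^{-k}p_k\leq28L\Lambda\int_{D_j}\dens(S_k(o)\cap C'_j(z,o))\,d\nu$. Summing over $k$ gives
$$\sum_{k\leq j-C}2^{-k}p_k\leq28L\Lambda^2\,2^{-j}\,\nu(D_j).$$
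By \eqref{eq:spheres}, this proves (i).

(ii) We may take $x=o$ and $|y|<2^k$. Then $\Phi_zo$ and $\Phi_zy$ have depth at most $\Lambda2^k$ w.h.p., which bounds $\ell'_z(o,y)$ from above. The lower bound follows from \eqref{eq:spheres} and from (i) for the exchanged charts, after enlarging $C$.
\end{proof}

Define the \textit{window} $W_M^k$ as the set of $y\in X$ whose coordinates vanish outside $[k-M,k+M]$.

\begin{proposition}\label{prop:window}
Fix $M$. With high probability as $k\to\infty$, there is an integer $\kappa$ with $|\kappa|\leq C$ such that $\ell'_z=\ell+\kappa$ on all pairs of distinct points of $W_M^k$, and $\omega'_{k+\kappa}\circ\tau(z,o)=\omega_k$.
\end{proposition}

\begin{proof}
Shifting indices by $k$ identifies $W_M^k$ with a finite subset of $X_\infty=\bigoplus_\Z\F_2$. By Lemma~\ref{lem:flux}(ii), any sequence of values of $k$ has a subsequence along which the forms $\omega_{k+i}$ and $\omega'_{k+i}$ converge for all $i\in\Z$, and the random data $(\ell'_z-k,\tau(z,\cdot))$ converge in law on every window. We denote the limits by $\omega_i$, $\omega'_i$, $\ell'$ and $\tau$. It suffices to prove the conclusion almost surely on $X_\infty$.

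We have $|\ell'-\ell|\leq C$. For each $j$, the relation $\ell'>j$ is an equivalence relation, whose classes we call \textit{balls} of level $j$. We claim that almost surely:
\begin{enumerate}[label=(L\arabic*)]
\item every ball of level $j$ is the union of exactly two balls of level $j+1$;
\item if the set $\{y\mid\ell'(x,y)=j\}$ is contained in $S_i(x)$, then it equals $S_i(x)$, and $\omega'_j\circ\tau(y)=\omega_i$ for all its points $y$.
\end{enumerate}
A point of a window is the image of $o$ under an element of length $O(2^k)$. This element and its inverse send each window into a larger one, uniformly in $k$. So it is enough to check both properties at the point $o$.

Fix $j$ and $M_1$, and put
$$\Sigma_z=\{y\mid\ell'_z(o,y)=k+j,\ |\Phi_zy|\leq M_12^k\}.$$
There is $M_2$ such that, w.h.p., $\Sigma_z\subset W_{M_2}^k$ and $e(z,\cdot)$ vanishes on $\Sigma_z$. Indeed $\Phi_zo$ lies in a fixed finite set with probability close to $1$. Given its value, $\Phi_z\Sigma_z$ is a deterministic set of bounded cardinality, made of points of depth at least $2^{k+j-1}$. We apply to these positions \eqref{eq:depth} and Lemma~\ref{lem:flux}(ii), with the charts exchanged. Since $\Sigma_z$ is not empty when $M_1\geq2^j$, this proves (L1).

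For (L2), fix a word $g$ in the three generators of $G_{k+i}^+$. Let $\gamma\in P$ have length $O(2^k)$ and section $g$ at $S_{k+i}(o)$. The germs of $\gamma$ on this sphere are those of $g$, and they are supported in a fixed window. Choose $M_1$ so large that $|\alpha'(\gamma,z)|\leq M_12^k$ and that, w.h.p., $\Phi_z$ sends this window to depth at most $M_12^k$.

With high probability, both $\Phi_zo$ and $\Phi_{\gamma z}o$ have depth less than $2^{k+j}$. Then \eqref{eq:parity}, applied in $G'$ to $\alpha'(\gamma,z)$ and $\Phi_zo$, reads
$$\omega'_{k+j}\Big(\sum_{y\in\Sigma_z}c'(\alpha'(\gamma,z),\Phi_zy)\Big)=0.$$
For $y\in\Sigma_z$, both $e(z,y)$ and $e(\gamma z,\gamma y)$ vanish w.h.p. For the second one, we use the previous paragraph at $\gamma z$ with $2M_1$. By \eqref{eq:germs}, w.h.p.,
$$\sum_{y\in\Sigma_z}\omega'_{k+j}\big(\tau(z,y)\,c(\gamma,y)\big)=0.$$
Pass to the limit. If $\{y\mid\ell'(o,y)=j\}$ is contained in $S_i(o)$, then the function
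$$\varphi(y)=\one_{\ell'(o,y)=j}\ \omega'_j\circ\tau(y)$$
on $S_i(o)\simeq X$ satisfies the hypothesis of Lemma~\ref{lem:basic}(v). It is non-zero by (L1). This proves (L2).

Now take any ball, and let $U$ be the smallest cylinder containing it. Since $|\ell'-\ell|\leq C$, it has a minimal sub-ball that is contained in neither half of $U$. The two children of this sub-ball lie in different halves of $U$. By (L2), applied at a point of each child, they are equal to these halves. So the original ball is $U$.

Thus every ball is a cylinder, and its two children are its two halves. It follows that $\ell'-\ell$ is a constant $\kappa$. Then (L2), at a point $x$ with $\ell(x,o)=0$, gives $\omega'_\kappa\circ\tau(o)=\omega_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tree}]
Fix points $y_k\in S_k(o)$. By Lemma~\ref{lem:basic}(iv), $P$ is transitive on the pairs of points in different halves of $S_k(o)$. So Proposition~\ref{prop:window} gives $\ell'_z(o,y)=\ell'_z(o,y')$ w.h.p., uniformly in $y,y'\in S_k(o)$. The function $\ell'_z(o,y_k)-k$ is therefore uniformly almost invariant under $P$. Truncate it to $[-C,C]$, take its conditional expectation on the $P$-invariant sets, and round to an integer. This defines an invariant function $\kappa_k$ on $\PP$.

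For each fixed $i$, we have w.h.p.
$$\ell'_z(o,y_{k+i})=k+i+\kappa_k(z,o),\qquad\kappa_k(z,y_{k+i})=\kappa_k(z,o).$$
The second equality follows from the first by exchanging the two points with an element of $G$. In \eqref{eq:spheres}, the levels beyond $k+M$ contribute at most $2^{-k-M}$, and the levels below $k-2C$ are controlled by Lemma~\ref{lem:flux}(i). We conclude that
\begin{equation}\label{eq:match}
2^k\,\dens\big(C_k(p)\mathbin\triangle C'_{k+\kappa_k(p)}(p)\big)\to0,\qquad2^k\,\dens(\{q\in C_k(p)\mid\kappa_k(q)\neq\kappa_k(p)\})\to0.
\end{equation}

Put $\theta_k=2^{-\kappa_k}$. By \eqref{eq:match}, $2^k\dens'(C_k(z,x))=\theta_k(z,x)+o(1)$ in $\ld^1(\nu)$, uniformly in $x$. For $m\geq k$, choose a point $x_i$ in each of the $2^{m-k}$ cylinders of level $m$ inside $C_k(o)$. By additivity of $\dens'$,
$$\theta_k(z,o)=2^{k-m}\sum_i\theta_m(z,x_i)+o(1)\quad\text{in }\ld^1(\nu),$$
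as $k\to\infty$, uniformly in $m$. Also $\theta_k(z,x_i)=\theta_k(z,o)$ w.h.p.\ for all but a vanishing proportion of the $x_i$. The law of an invariant function is the same at every position. So, in $\ld^2(Z\times\{o\})$, we get $\langle\theta_k,\theta_m\rangle=\|\theta_k\|^2+o(1)$, that is,
$$\|\theta_m-\theta_k\|^2=\|\theta_m\|^2-\|\theta_k\|^2+o(1).$$
The bounded sequence $\|\theta_k\|$ therefore converges, and $(\theta_k)$ is a Cauchy sequence. Let $\kappa$ be the limit of the $\kappa_k$.

The two density statements follow from \eqref{eq:match} and \eqref{eq:rare}, and uniqueness is clear. Summing $\dens'$ over all cylinders of level $k$ gives $\int2^{-\kappa(z,o)}d\nu=1$ in the limit. Finally $\omega'_{k+\kappa}\circ\tau=\omega_k$ holds w.h.p.\ at $(z,o)$, by Proposition~\ref{prop:window}. So it holds for all large $k$, for each value that $(\kappa,\tau)$ takes with positive probability.
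\end{proof}

We can now prove Theorem~\ref{C}.

\begin{theorem}\label{th:classification}
Let $\omega,\omega'\in\W$. If $G_\omega$ and $G_{\omega'}$ are quasi-isometric, then $\omega'_{k+\kappa}\circ\tau=\omega_k$ for all large $k$, for some $\kappa\in\Z$ and $\tau\in\Aut V$. If $\omega$ is not eventually periodic, then $\kappa=0$. Conversely, this relation with $\kappa=0$ implies that the groups are commensurable.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{th:tree} to a base of $G_\omega$ carrying a chart with values in $G_{\omega'}$. This gives the first assertion. If the relation held for two values of $\kappa$, then $\omega$ would be eventually periodic, because $\Aut V$ is finite. Otherwise $\kappa$ is constant, and $\int2^{-\kappa}=1$ forces $\kappa=0$.

Conversely, the relation with $\kappa=0$ gives $G_{\sigma^n\omega}=G_{\sigma^n\omega'}$ for large $n$. By Lemma~\ref{lem:basic}(iii), both groups are commensurable with the $2^n$-th power of this group.
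\end{proof}

\section{Behaviour of quotients}\label{sec:quotient}

The following statement contains Theorem~\ref{A}.

\begin{theorem}\label{th:quotient}
Let $H$ be a finitely generated group quasi-isometric to $G_\omega$, with $\omega\in\W$. Then, for some $n$ and $m$, there is a homomorphism $H\to G_{\sigma^n\omega}\wr\operatorname{Sym}(m)$ with infinite image. If $G_\omega=\Gri$, the image is commensurable with $\Gri$.
\end{theorem}

Fix a chart $\alpha\colon H\times Z\to G_\omega$, a generating set $S$ of $H$, and a bound $L$ for $|\alpha(s,z)|$ over $s\in S$.

\subsection{An action on the particles}

The diagonal actions on $Z^2$ and $Z^3$ are bases with two and three charts. Theorems~\ref{th:particles} and~\ref{th:tree} give bijections $\Phi_{z,z'}$ and functions $\tau$, $e$, $\kappa$, which compose by uniqueness.

Choose a generic $z_0$, let $Y$ be a copy of $X$, and put $\Psi_z=\Phi_{z_0,z}\colon Y\to X$. Then $\Phi_{z,z'}=\Psi_{z'}\Psi_z^{-1}$, so the permutation $\Psi_{hz}^{-1}\alpha(h,z)\Psi_z$ does not depend on $z$. This defines an action of $H$ on $Y$. Each bundle of particles becomes the product of its base with $Y$, with the diagonal action. We write $\kappa(z,z',y)$, $\tau(z,z',y)$ and $e(z,z',y)$ accordingly.

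For $A\subset Z^2\times Y$, let $m(A)\in\ld^\infty(Z^2)$ be the density of $A$ in a third chart, integrated over the third variable. This equivariant density is comparable to the densities in the first two charts, and it is constant on deterministic subsets of $Y$. Moreover
\begin{equation}\label{eq:mean}
\int m(A)\,d\nu^2=\mathrm{LIM}_i\sum_{y\in Y}2^{-i}\,\nu\{z\mid|\Psi_zy|<2^i\}\ \nu^2\{(z,z')\mid(z,z',y)\in A\}.
\end{equation}

\begin{lemma}\label{lem:action}
The group $H$ has finitely many orbits on $Y$, all infinite. There are invariant maps $\kappa\colon Z\times Y\to\N$ and $\tau\colon Z\times Y\to\Aut V$, a map $e\colon Z\times Y\to V$ and a cocycle $b\colon H\times Y\to V$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\kappa$ is bounded and $\kappa(z,z',y)=\kappa(z',y)-\kappa(z,y)$;
\item $\omega_{n+\kappa(z,y)}\circ\tau(z,y)=\omega_n$ for all $n$ beyond a fixed value;
\item $\tau(z,y)^{-1}c(\alpha(h,z),\Psi_zy)=b(h,y)+e(hz,hy)-e(z,y)$;
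\item $\nu\{z\mid e(z,y)\neq0\}\to0$ as $y\to\infty$, and each $b(h,\cdot)$ has finite support.
\end{enumerate}
\end{lemma}

\begin{proof}
In a tautological chart, an invariant set has the same measure at every position. So no invariant set has finite positive measure, and all orbits in $Y$ are infinite.

The least median of $z\mapsto|\Psi_zy|$ is a proper $L$-Lipschitz function of $y$ on the Schreier graph of $Y$. By \eqref{eq:mean}, every infinite connected subset of $Y$ has density at least $1/2L$. In particular there are finitely many orbits.

Put $\kappa(z,y)=\operatorname{ess\,sup}_{z''}\kappa(z'',z,y)$. This function is invariant and satisfies (i). The supremum is attained with positive probability, so Theorem~\ref{th:tree} gives $\tau(z,y)$ as in (ii). It is unique, and $\tau(z,z',y)=\tau(z',y)\tau(z,y)^{-1}$.

The function $\tau(z',y)^{-1}e(z,z',y)$ is then additive in $(z,z')$. So it equals $e(z',y)-e(z,y)$ for some function $e$. We normalize $e$ so that $0$ is a most likely value of each $e(\cdot,y)$. By \eqref{eq:germs}, the quantity $b(h,y)$ defined by (iii) does not depend on $z$, and it is a cocycle.

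Let $q(y)$ be the probability that $e(z,z',y)\neq0$. It bounds the probability that $e(z,y)\neq0$. By \eqref{eq:germs}, $\sum_y|q(sy)-q(y)|<\infty$ for $s\in S$. So for almost every $t>0$, the set $\{q>t\}$ has finite boundary, and hence finitely many components. It has density zero by \eqref{eq:mean}, so it is finite. Thus $q(y)\to0$, and (iv) follows from (iii).
\end{proof}

\subsection{An invariant tree}

Let $C_n^z(y)\subset Y$ be the preimage under $\Psi_z$ of the cylinder of level $n+\kappa(z,y)$ around $\Psi_zy$.

\begin{lemma}\label{lem:blocks}
For all large $n$, there are an $H$-invariant equivalence relation $\sim_n$ on $Y$ with finitely many classes, and an invariant set of \textit{$n$-good} pairs $(z,y)$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each $y$ is $n$-good at $z$ w.h.p., uniformly in $y$.
\item Suppose $y$ and $y'$ are $n$-good at $z$. Then $C_n^z(y)$ and $C_n^z(y')$ are equal if $y\sim_ny'$, and disjoint otherwise.
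\item Each class of $\sim_n$ is the union of two classes of $\sim_{n+1}$. Any two distinct points are inequivalent for large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_n(y)$ be the set of points that belong to $C_n^z(y)$ with probability greater than $1/2$. We use \eqref{eq:mean}, the inequality $\min(t,1-t)\leq2t(1-t)$ and Theorem~\ref{th:tree} to get
$$\int m\big(C_n^z(y)\mathbin\triangle D_n(y)\big)\,d\nu\leq\int m\big(C_n^z(y)\mathbin\triangle C_n^{z'}(y)\big)\,d\nu^2=o(2^{-n}).$$

Next, the law of $z''\mapsto\kappa(z'',z,y)$ takes finitely many values as $(z,y)$ varies, because there are finitely many orbits. So if $\kappa(z,w)\neq\kappa(z,y)$, then $\kappa(z'',z,w)\neq\kappa(z'',z,y)$ with a probability in $z''$ that is bounded below. By Theorem~\ref{th:tree}, the set
$$K_n^z(y)=\{w\in C_n^z(y)\mid\kappa(z,w)\neq\kappa(z,y)\}$$
has mean density $o(2^{-n})$.

Choose $\delta>0$ such that, in every chart, cylinders of level at most $n+\max\kappa$ have $m$-density at least $10\delta2^{-n}$. Call $y$ $n$-good at $z$ if
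$$m\big(C_n^z(y)\mathbin\triangle D_n(y)\big)+m\big(K_n^z(y)\big)<\delta2^{-n}.$$
This is an invariant condition, and (i) holds.

Let $y$ and $y'$ be good at $z$. If their cylinders meet, the smaller one contains a point outside $K_n^z(y)\cup K_n^z(y')$. So the two cylinders have the same level and are equal. Accordingly, $m(D_n(y)\mathbin\triangle D_n(y'))$ is less than $2\delta2^{-n}$ if the cylinders meet, and more than $8\delta2^{-n}$ if they do not. Declare $y\sim_ny'$ when this density is less than $5\delta2^{-n}$.

For large $n$, any three points are simultaneously good at some $z$. So $\sim_n$ is an equivalence relation, and (ii) holds. In a finite family of inequivalent points, at least half are good at some $z$, and their cylinders are disjoint. This bounds the number of classes.

In the same way, $\sim_{n+1}$ refines $\sim_n$, each class splits into at most two classes, and distinct points are eventually inequivalent. By \eqref{eq:rare}, w.h.p.\ the set $C_n^z(y)\setminus C_{n+1}^z(y)$ contains a point that is good at both levels. So each class does split.
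\end{proof}

\subsection{Proof of the theorem}

Write $[y]_n$ for the class of $y$ under $\sim_n$, and put $[y]_n^*=[y]_{n-1}\setminus[y]_n$. Fix a finite set $Y_0\subset Y$ that meets every orbit and contains the support of $b(s,\cdot)$ for all $s\in S$. Put
$$\eta_n(h,y)=\omega_n\Big(\sum_{w\in[y]_n^*}b(h,w)\Big)\in\F_2.$$
This is a cocycle, and it depends on $y$ only through $[y]_n$. The next lemma is the exact counterpart of \eqref{eq:parity} for $H$.

\begin{lemma}\label{lem:exact}
For all large $n$, the following holds. If $y,y'\in Y_0$ and $hy\sim_ny'$, then $hy\sim_{n+1}y'$ if and only if $\eta_n(h,y)=0$.
\end{lemma}

\begin{proof}
Both $\eta_n(h,y)$ and the indicator of $hy\not\sim_{n+1}y'$ are additive under composition of such triples $(h,y,y')$. Using a spanning forest of the Schreier graph of $Y/{\sim_n}$, we may therefore assume the following. We have $h=t_r\cdots t_1$ with $t_i\in S$, and, with $h_i=t_i\cdots t_1$, each class occurs at most twice among the $[h_iy]_n$. All estimates below are uniform over such words.

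Here \textit{good} means good at the levels $n-1$, $n$ and $n+1$. Put $S^z(y)=C_{n-1}^z(y)\setminus C_n^z(y)$. If $y$ and $w$ are good at $z$, then $w\in S^z(y)$ if and only if $w\in[y]_n^*$. In that case $\kappa(z,w)=\kappa(z,y)$, so $\tau(z,w)=\tau(z,y)$.

Call $u\in Y$ \textit{active} at $z$ if $|\Psi_zu|\leq L$. Only active points have non-zero germs under $\alpha(s,z)$, for $s\in S$. Fix $\varepsilon>0$. There is a finite set $Y_1\supset Y_0$ such that, for large $n$, the expected number of \textit{exceptional} points is at most $\varepsilon$. By this we mean active points that are not good or not in $Y_1$.

Given $z$ and $u$, there are at most two indices $i$ such that $h_iy$ is good at $z$ and $u\in S^z(h_iy)$. Indeed all such points $h_iy$ have the same cylinder, and so are equivalent. Goodness is invariant and each $h_i$ preserves $\nu$. So, outside an event of probability $2\varepsilon+o(1)$:
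\begin{itemize}
\item $y$ is good at $z$;
\item for every $i$, the set $h_iS^z(y)=S^{h_iz}(h_iy)$ contains no point that is exceptional at $h_iz$.
\end{itemize}

Let $W$ be the set of $w\in[y]_n^*$ such that $h_iw\in Y_1$ for some $i$. It is deterministic and has at most $2|Y_1|$ points. On the above event, a point of $S^z(y)$ with a non-zero germ under $\alpha(h,z)$ belongs to $W$. A point $w\in[y]_n^*$ with $b(h,w)\neq0$ also belongs to $W$.

With high probability, all points of $W$ are good at $z$, and so lie in $S^z(y)$. Moreover $W\subset[y]_n^*$ and $hW\subset[y']_n^*$ leave every finite set as $n\to\infty$. By Lemma~\ref{lem:action}(iv), w.h.p.\ $e(z,w)=e(hz,hw)=0$ for all $w\in W$.

Put $k=n+\kappa(z,y)$. By Lemma~\ref{lem:action}(ii) and (iii), outside an event of probability $2\varepsilon+o(1)$,
$$\omega_k\Big(\sum_{w\in S^z(y)}c(\alpha(h,z),\Psi_zw)\Big)=\omega_n\Big(\sum_{w\in W}b(h,w)\Big)=\eta_n(h,y).$$
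By \eqref{eq:parity}, the left side is the difference between the coordinates of index $k+1$ of $\Psi_{hz}(hy)$ and of $\Psi_zy$.

With high probability, $\Psi_zy$ and $\Psi_{hz}y'$ have depth less than $2^n$, so their coordinates of index $k+1$ vanish. Also, w.h.p., $hy$ and $y'$ are good at $hz$. Then the left side is $0$ exactly when $hy\sim_{n+1}y'$. The conclusion of the lemma does not depend on $z$. For $\varepsilon<1/4$ and $n$ large it holds with positive probability, so it holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:quotient}]
Choose $n_1$ such that Lemma~\ref{lem:exact} holds for $n\geq n_1$ and the points of $Y_0$ are pairwise inequivalent for $\sim_{n_1-1}$. For $y=hy_0$ with $y_0\in Y_0$, and for $n\geq n_1$, define the \textit{coordinate} $y_{n+1}=\eta_n(h,y_0)$. By Lemma~\ref{lem:exact} and the cocycle identity:
\begin{itemize}
\item the coordinates are well defined, and they vanish on $Y_0$;
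\item if $y\sim_ny'$, then $y\sim_{n+1}y'$ if and only if $y_{n+1}=y'_{n+1}$;
\item $(hy)_{n+1}-y_{n+1}=\eta_n(h,y)$ for all $h$ and $y$.
\end{itemize}
By Lemma~\ref{lem:blocks}(iii), the coordinates identify each class $B$ of $\sim_{n_1}$ with a dense set of binary sequences indexed by the integers $n>n_1$.

Let $s\in S$, and let $B^*$ be the other class of $\sim_{n_1}$ in the same class of $\sim_{n_1-1}$ as $B$. The set $B\cup B^*$ contains at most one point $u$ of $Y_0$. We compute the map $s\colon B\to sB$ in coordinates.
\begin{itemize}
\item If there is no such point, it is the identity.
\item If $u\in B^*$, it adds $\omega_{n_1}(b(s,u))$ to the coordinate $n_1+1$ and changes nothing else.
\item If $u\in B$, then $u\in[y]_n^*$ exactly when $y_n$ is the first non-zero coordinate of $y$. The map adds $\omega_n(b(s,u))$ to $y_{n+1}$ and changes nothing else.
\end{itemize}
In each case it is the identity, the generator $a$, or an element of $V$ in $G_{\sigma^{n_1}\omega}$.

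So the action of $H$ on $Y$ is given by a homomorphism to $G_{\sigma^{n_1}\omega}\wr\operatorname{Sym}(m)$, where $m$ is the number of classes. Its image is infinite, because the orbits in $Y$ are infinite.

For the first Grigorchuk group, $G_{\sigma^{n_1}\omega}=\Gri$. By Lemma~\ref{lem:basic}(iii), a subgroup of finite index of $\Gri\wr\operatorname{Sym}(m)$ embeds in $\Gri$. Grigorchuk and Wilson \cite{GW} proved that every infinite finitely generated subgroup of $\Gri$ is commensurable with $\Gri$. Hence so is the image of $H$.
\end{proof}

\end{document}
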